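\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}

\newcommand{\eref}[1]{(\ref{e.#1})}
\newcommand{\tref}[1]{Theorem \ref{t.#1}}
\newcommand{\lref}[1]{Lemma \ref{l.#1}}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ac}{\sigma_{\mathrm{ac}}}

\begin{document}

\title[Planar Bernoulli band matrices]{Planar Bernoulli band matrices have no interval of extended states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
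We show the absolutely continuous spectrum of a random band matrix on $\Z^2$ with Bernoulli entries of mean $1/2 \leq p < 1$ is nowhere dense, whatever the band width. Band width one is quantum percolation on the square lattice, where the conclusion holds for all $p<1$. The main step is a fluctuation bound for the resolvent of a dangling cluster, at a resolution far finer than the probability of finding the cluster.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and earlier work}

A random band matrix couples the sites of a lattice that lie within distance $W$ of each other. On the line, its localization length has order $W^2$. The upper bound grew out of the observation of Schenker \cite{Schenker} that fluctuations of the resolvent force it to decay. Chen and Smart \cite{CS} and Cipolloni, Peled, Schenker, and Shapiro \cite{CPSS} sharpened this argument, and Drogin \cite{Drogin} reached the optimal scale. The lower bound is due to Yau and Yin \cite{YY} and Erd\H{o}s and Riabov \cite{ER}.

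In the plane, scaling theory \cite{AALR} predicts localization for every $W$, on a scale exponential in $W^2$. For lower bounds on this scale, see Dubova, Yang, Yau, and Yin \cite{DYYY} and Lai and Yang \cite{LY}. A recent preprint of OpenAI \cite{OpenAI} obtains pure point spectrum for the planar Anderson model with uniform potential of any strength.

These localization proofs need a density. For two-valued potentials in higher dimensions, localization is known near the edge of the spectrum or at large disorder. See Ding and Smart \cite{DS}, Li \cite{Li}, and Li, Liu, and Zhang \cite{LLZ}.

The simplest planar band matrix with two-valued entries is the adjacency operator of bond percolation. Its study goes back to de Gennes, Lafore, and Millot \cite{GLM}. The density of states has a dense set of atoms (see Veseli\'c \cite{Veselic}), and Bordenave, Sen, and Vir\'ag \cite{BSV} showed it has a continuous part when $p > 1/2$. Whether weak dilution leaves a metallic phase has long been disputed, and some numerical studies of the site model report that it does \cite{IN,DN}. On regular trees, absolutely continuous spectrum is present for $p$ near one \cite{Bordenave} and absent just above the percolation threshold \cite{BO}.

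\subsection{Main result}

Fix an integer $W \geq 1$ and $1/2 \leq p < 1$. Call $x, y \in \Z^2$ neighbors if $0 < |x-y| \leq W$, where $|\cdot|$ is the $\ell^1$ norm. Open each edge between neighbors independently with probability $p$. Let $A$ be the operator on $\ell^2(\Z^2)$ with $A_{x,y} = 1$ if $xy$ is open and $A_{x,y} = 0$ otherwise. By ergodicity \cite{AW}, its absolutely continuous spectrum almost surely equals a deterministic closed set $\ac$.

\begin{theorem}
\label{t.main}
For every $W \geq 1$ and $1/2 \leq p < 1$, the set $\ac$ is nowhere dense.
\end{theorem}

At $p = 1$ the set $\ac$ is an interval, so an arbitrarily weak dilution destroys every one of its subintervals. When $W = 1$ and $p \leq 1/2$, all clusters are finite and $\ac$ is empty. The conclusion thus holds on the square lattice for all $p<1$, and we assume from now on that $p > 1/2$ or $W \geq 2$.

The letters $C$ and $c$ stand for positive constants that depend only on $p$ and $W$ and may change from line to line. Further dependence is shown by a subscript. We write $B_r = [-r,r)^2 \cap \Z^2$, and $U^+$ for a set $U$ together with its neighbors.

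\subsection{Fluctuations of a dangling cluster}

The \emph{value} of a finite graph $F$ with root $o$ and adjacency matrix $A_F$ is the scalar
\begin{equation*}
g_F(\lambda) = ((\lambda - A_F)^{-1})_{o,o}.
\end{equation*}
At energy $\lambda$, joining $o$ to a site by a single edge adds the potential $g_F(\lambda)$ at that site. Write $g_{Q,x}$ for the value of the open subgraph of a square $Q$, rooted at $x$. Call $\lambda$ \emph{$K$-rich} if, for all large $L$,
\begin{equation}
\label{e.rich}
\P( \arctan g_{Q,x}(\lambda) \in J ) \geq e^{-L} |J|
\end{equation}
holds for every $L \times L$ square $Q$, every $x \in Q$, and every arc $J \subseteq \R / \pi \Z$ of length $e^{-KL}$. This says that $g_{Q,x}$ has a Cauchy component of mass $e^{-L}$, up to the much smaller error $e^{-KL}$. Let $G = (A - \lambda - i0)^{-1}$.

\begin{lemma}
\label{l.fluctuations}
If $K \geq 1$, then every open interval in $\ac$ has an open subinterval in which almost every $\lambda$ is $K$-rich.
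\end{lemma}

\begin{lemma}
\label{l.ohm}
If $K \geq C$, then, for almost every $K$-rich $\lambda$,
\begin{equation}
\label{e.ohm}
f(0)^2 \, \E \frac{\im G_{0,0}}{|1 - i G_{0,0}|^2} \leq C_\lambda \| \nabla f \|^2
\end{equation}
holds for all finitely supported $f : \Z^2 \to \R$.
\end{lemma}

Since $\Z^2$ is recurrent, \eref{ohm} forces $\im G_{0,0} = 0$ almost surely. By Fubini's theorem and stationarity, the subinterval from \lref{fluctuations} carries no absolutely continuous spectrum. So $\ac$ contains no interval, which is \tref{main}.

The outline of our proof of \lref{ohm} is that of \cite{OpenAI}. Rare cells are replaced by absorbing probes in the sense of B\"uttiker \cite{Buttiker}. The probes are then closed, one generation at a time, while sparser probes screen the errors. The scattering energy and its monotonicity under a Cauchy closure, \lref{closing}, also appear there. However, the cells and error estimates in \cite{OpenAI} rely on the density of the potential. With discrete entries, a closure can land exactly on a narrow resonance. The resulting error is the resolution of the cell times a power of the distance between cells. This is why $K$ must be large.

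The principal new ingredient is \lref{fluctuations}. We show that the entropy of the value of a cluster grows faster than the cost of its boundary. We then extract binary digits from this entropy and arrange them to cover all scales.

\subsection{Discussion of optimality}

We expect $A$ has pure point spectrum, and \tref{main} falls short of this. It excludes neither singular continuous spectrum nor absolutely continuous spectrum on a Cantor set of positive measure. Our construction needs cheap attenuators, which we find only near eigenvalues of finite clusters. These energies form an open dense subset of any interval in $\ac$, but the subset may have small measure. By \lref{ohm}, the following would imply that $\ac$ is empty.

\begin{conjecture}
Almost every $\lambda \in \ac$ is $K$-rich for every $K$.
\end{conjecture}

\section{Bounds at typical energies}

We average over the energy in place of a Wegner estimate. If $H$ is a symmetric $m \times m$ matrix, then
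\begin{equation}
\label{e.average}
|\{ \lambda : \| (H - \lambda)^{-1} \| \geq t \}| \leq 2 m / t.
\end{equation}
We always take $\lambda$ transcendental, so that it is not an eigenvalue of a finite graph.

\begin{lemma}
\label{l.typical}
The following hold for almost every $\lambda$. If $m \geq C_\lambda$ and $F, F'$ are rooted graphs with at most $m$ vertices, then $\| (A_F - \lambda)^{-1} \| \leq e^{m^4}$, and either $g_F \equiv g_{F'}$ or $|g_F(\lambda) - g_{F'}(\lambda)| \geq e^{-m^4}$. Moreover, the entries of $G$ exist almost surely and
\begin{equation}
\label{e.moment}
\E |G_{x,y}|^{1/2} \leq C_\lambda (1 + |x-y|)^3.
\end{equation}
\end{lemma}

\begin{proof}
The function $g_F - g_{F'}$ is an integer polynomial of degree less than $2m$ divided by two characteristic polynomials. There are at most $e^{C m^2}$ pairs of graphs. By Borel--Cantelli, almost every $\lambda$ is eventually at distance at least $\exp(-m^{5/2})$ from the roots of all these polynomials, leaving aside the zero polynomial. This gives the first two bounds. The weak $L^1$ bound for Stieltjes transforms \cite{AW} shows that $\E |G_{0,y}|^{1/2}$ is locally integrable in $\lambda$, uniformly in $y$. Sum over $y$ with weights $(1+|y|)^{-3}$ to obtain \eref{moment}.
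\end{proof}

\section{Entropy lower bound}

A \emph{tooth} is a subgraph of a square whose root has a neighbor outside the square. We construct a random tooth, the \emph{cavity}, that requires only $Cn$ prescribed edges and has much more than $n \log n$ entropy.

\begin{lemma}
\label{l.entropy}
For large $n$ there is a random tooth $F$ in a square of side $Cn$ with the following properties. It consists of the rectangle $\cM = [0,Wn) \times [1,n]$ and at most $Cn$ other vertices. The edges inside $\cM$ are open independently with probability $p$, and all other edges are deterministic. There is an event $\mathcal R$ with $\P(\mathcal R) \geq 1/3$ such that
\begin{equation*}
\P( \mathcal R \cap \{ g_F \equiv h \} ) \leq \exp( - c n \log^{3/2} n )
\end{equation*}
for every rational function $h$.
\end{lemma}

\begin{proof}
Let $\ell = \lceil \log^2 n \rceil$ and $m = 4 \lceil \log^3 n \rceil$. We run a \emph{lane} through the vertices $a_k = (kW,0)$, $0 \leq k < n$. Join $a_k$ to $a_{k+1}$ by an edge, unless $k$ is a positive multiple of $m$. In that case join them by a \emph{detour}, a translate of a fixed path of unit steps below the axis. If $k$ is at distance at least $m/4$ from $m \Z$, join $a_k$ to $(kW+i,1)$ for $0 \leq i < W$. The root is the lower end of a short vertical path that hangs from $a_0$ and reaches below the detours. This defines $F_0$. Obtain $F_1$ by completing one corner of each detour to a unit square, so that each detour has two shortest routes. We show that one of $F_0$ and $F_1$ works.

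\emph{Step 1: Geodesics.} For some small $\delta > 0$, the following hold with probability tending to one.
\begin{enumerate}
\item Every open path in $\cM$ with $t \geq \ell$ steps has horizontal displacement at most $(1-\delta) W t$.
\item Every rectangle in $\cM$ with shorter side $\ell$ is crossed lengthwise by an open path of a fixed planar sublattice.
\end{enumerate}
Indeed, a path violating (1) has all but $\delta W t$ of its steps equal to one vector $\pm(W,0)$. Since $p<1$, the expected number of these from a given site is at most $e^{-ct}$. For (2), use the square lattice if $p>1/2$ and the triangular lattice if $W \geq 2$. Either is supercritical, so a given crossing fails with probability at most $C n e^{-c \ell}$; see \cite{Grimmett}. Assume (1) and (2) until Step 3.

Let $D$ be the graph distance from the root, which is the same in $F_0$ and $F_1$. An excursion through $\cM$ from $a_k$ to $a_{k'}$ has at least $|k-k'|+2$ steps, so it is longer than the lane if it bypasses no detour. Otherwise $|k-k'| \geq m/2$, and it is longer by (1). Thus geodesics never return to the lane, and $D(a_k) = \gamma k + O(1)$ with $\gamma = 1 + O(1/m)$.

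Fix an integer $r \in [n/2,3n/4]$ and a height $Y \in [n^{1/4},n^{1/2}]$, and put $x_r = Wr/\gamma$. Choose an $\ell \times 2Y$ rectangle with abscissas in $x_r - [3WY\ell, 6WY\ell]$ whose bottom vertices are all joined to the lane. We have $D < r$ on its vertical crossing. Between heights $Y$ and $2Y$ there are $cY/\ell$ disjoint horizontal rectangles running from this one to the right side of $\cM$, where $D > r+1$. Their crossings meet the vertical crossing. So each contains a vertex $v$ with $D(v) = r+1$ and abscissa at least $x_r - CY\ell$. Let $u$ precede $v$ on a geodesic.

Suppose a geodesic to $u$ has $t$ steps in $\cM$. Then $t \geq cY$. The geodesic leaves the lane at abscissa at most $x_r - Wt/\gamma + C$, so (1) gives $t \leq CY\ell$. Let $N_i(u)$ be the number of geodesics to $u$ in $F_i$, and let $\nu_r$ be the number of detours within distance $r$ of the root. It follows that
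\begin{gather*}
0 \leq \log_2 N_0(u) \leq C Y \ell, \\
c Y / m \leq \log_2 N_0(u) - (\log_2 N_1(u) - \nu_r) \leq C Y \ell.
\end{gather*}
In particular, one of $|\log_2 N_0(u)|$ and $|\log_2 N_1(u) - \nu_r|$ lies in $[cY/m, CY\ell]$.

\emph{Step 2: Good radii.} Call $r$ \emph{good} for $F_i$ if there are at least $\frac13 \log^{1/2} n$ groups of $\lceil n^{1/5} \rceil$ edges $uv$, open or not, with these properties: $D(u) = r < D(v)$, the vertices $v \in \cM$ are distinct and have height above $W$, and the numbers $N_i(u)$ from different groups differ by a factor of at least $n$, in a fixed order of the groups.

Apply Step 1 with $Y = n^{1/4} \log^{10k} n$ for $1 \leq k \leq \log^{1/2} n$. The intervals $[cY/m,CY\ell]$ are far apart, so every $r \in [n/2,3n/4]$ is good for $F_0$ or $F_1$. We can therefore fix $F = F_i$ so that the event $\mathcal R$ of having at least $n/9$ good radii has probability at least $1/3$.

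\emph{Step 3: Moments.} Reveal the edges that touch the ball $\{ D < r \}$ or lie inside $\{ D \leq r \}$. This determines whether $r$ is good. It also determines the first sum in
\begin{equation*}
(A_F^{2r+2})_{o,o} = \sum_{D(v) \leq r} (A_F^{r+1})_{v,o}^2 + \sum_{D(v) > r} \Big( \sum_{D(u) = r} (A_F)_{u,v} N_i(u) \Big)^2.
\end{equation*}
Suppose $r$ is good. Reveal the edges in the second sum that are not in the groups. With probability $1 - \exp(-n^c)$, each group has $c n^{1/5}$ edges $uv$ for which $v$ has no other open edge to $\{ D = r \}$. Reveal all but these. What remains random is $\sum (A_F)_{u,v} N_i(u)^2$.

For this to take a given value, each group must have its sum in an interval that is determined by the larger groups and is shorter than its least coefficient. By the Littlewood--Offord inequality \cite{Rogozin}, this has probability at most $C n^{-1/10}$ per group. So at a good radius the moment takes any given value with conditional probability at most $\exp(-c \log^{3/2} n)$. Since $g_F$ determines all the moments, we conclude by multiplying over the first $n/9$ good radii.
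\end{proof}

We next convert entropy into digits. Fix a small $\kappa>0$; the constants in $O(\kappa)$ are absolute. A \emph{cube} with \emph{sizes} $\Delta_1, \dots, \Delta_d > 0$ is a map $t : \{0,1\}^d \to \R$ such that raising the $i$th bit always increases $t$ by $(1 + O(\kappa)) \Delta_i$, and
\begin{equation}
\label{e.lacunary}
(1+\kappa) \Delta_i > \Delta_{i+1} + \dots + \Delta_d.
\end{equation}
Note that an interval $[s,(1+\kappa)s]$ contains at most two sizes. The count in the next proof is the Sauer--Shelah argument for trees, as in Pach, Solymosi, and Tardos \cite{PST}.

\begin{lemma}
\label{l.cubes}
For almost every $\lambda$ and all large $n$, the law of the value of the cavity dominates $1/8$ of a mixture of cubes evaluated at fair independent bits. Each cube satisfies
\begin{equation*}
d \geq n \log^{1/3} n, \qquad |t| \leq e^n, \qquad \Delta_i \geq e^{-n^9}, \qquad \sum \Delta_i \leq e^{-n/5}.
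\end{equation*}
\end{lemma}

\begin{proof}
By \eref{average} and Borel--Cantelli, $\mathcal R \cap \{ |g_F(\lambda)| \leq e^n \}$ eventually has probability at least $1/4$. Restrict the law to this event. By Lemmas \ref{l.typical} and \ref{l.entropy}, its atoms are $2e^{-n^9}$ apart and have mass at most $\exp(-cn \log^{3/2} n)$.

Let $X$ be a set of these atoms, translated into $[0,2e^n]$. A \emph{pattern} is a finite sequence of pairs $(s,\Delta)$, with $s \in \Z$ and $\Delta$ a power of $1+\kappa$. Any point of $X$ realizes the empty pattern. A realization of $((s,\Delta),\pi)$ is a union of two realizations of $\pi$ that lie in the two halves of a dyadic interval of length $2^s$, and whose minima differ by a number in $[\Delta,(1+\kappa)\Delta)$.

By induction on $s$, a dyadic interval realizes at least as many patterns as it has points. Indeed, it realizes the patterns of both halves, and each pattern common to the halves extends to a new one beginning with $s$. Only $C_\kappa n^{18}$ pairs $(s,\Delta)$ occur. So $X$ realizes a pattern of length $d \geq c_\kappa \log |X| / \log n - 1$.

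Its realization has the form $t(b) = t(0) + \sum_i b_i \delta_i(b_1,\dots,b_{i-1})$ with $\Delta_i \leq \delta_i < (1+\kappa) \Delta_i$. Since left halves lie below right halves, \eref{lacunary} holds. Raising bit $i$ changes $t$ by $\delta_i + O(\kappa) \sum_{j>i} \Delta_j$. So $t$ is a cube.

While the remaining mass exceeds $1/8$, its support thus contains a cube with $d \geq c_\kappa n \log^{1/2} n$. Subtract the largest possible multiple of the uniform measure on this cube, and repeat. Finally, split each cube by fixing its first $2n$ bits. By \eref{lacunary}, the remaining sizes sum to at most $2 e^n (1.9)^{-2n} \leq e^{-n/5}$.
\end{proof}

\section{Fluctuation lower bound}

We have no control over the scales of the digits in \lref{cubes}. We move them by attaching cavities at different depths along a chain.

A \emph{link} is a path of unit steps along the outside of a horizontal side of a square, with at most one tooth in that square joined to it by an edge. A \emph{chain} is a row of links, rooted at its left end. Its \emph{cost} is its number of vertices outside the rectangles $\cM$.

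Attaching a graph of value $x$ to the right end of a chain produces the value $\phi(x)$, where $\phi \in PSL_2(\R)$ is the \emph{map} of the chain. Each path vertex contributes $x \mapsto 1/(\lambda - x)$, and a tooth of value $t$ contributes $T_t(x) = x+t$. So a link has map $M T_t M'$, where $\log \|M\|$ and $\log \|M'\|$ are at most $C$ times its length. Let $U = \{ u : \| u - 1 \| \leq \kappa \}$.

\begin{lemma}
\label{l.words}
If $I \subseteq \ac$ is an open interval and $\beta \geq 2$, then there are an open interval $I_0 \subseteq I$ and $C_* \geq 1$ such that the following hold for $\lambda \in I_0$.
\begin{enumerate}
\item There are two basic links, with maps $M M'$ and $M T_g M'$ and $g \neq 0$. For every $h \in PSL_2(\R)$, each of $hU$ and $Uh$ contains the map of a word in these links of cost at most $C_*(1 + \log \|h\|)$.
\item A word, one further link, and another word form an attenuator: a chain of cost at most $C_*$ with map in $UDU$, where $D(x) = e^{-\mu} x$ and $\mu \geq \beta C_*$.
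\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that every open interval $J \subseteq I$ contains two poles of the value of some tooth. Let $P$ be the projection onto the point spectrum of $A$. Choose a continuous $0 \leq \psi \leq 1_J$ with $a = \E (\psi(A)(1-P))_{0,0} > 0$. For an $n \times n$ square $Q$, we have $\E \tr \psi(A_Q) = n^2 \E \psi(A)_{0,0} + o(n^2)$. Eigenvectors of $A_Q$ that vanish at the $Cn$ possible roots extend by zero to eigenvectors of $A$. They contribute at most $\tr 1_Q \psi(A) P$ to the trace. In each eigenspace, their codimension is at most the number of roots $x$ for which the eigenvalue is a pole of $g_{Q,x}$. So some configuration and root have $c a n$ poles in $J$, and the claim follows.

Shrink $I$ so that it lies inside $(-2,2)$ or outside $[-2,2]$. The basic links are a link whose tooth has two poles in $I$, and the same link without its tooth. Inside $(-2,2)$, the map $MM'$ is elliptic of infinite order for all but countably many $\lambda$. Outside, $\tr M T_g M' = \tr MM' \pm g \chi$, where $\chi \neq 0$ is the characteristic polynomial of a path. This trace takes all real values between consecutive poles.

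In either case there is $\lambda_1 \in I$, with $g \neq 0, \infty$, at which one basic map is an irrational rotation of the hyperbolic plane. The other map $h$ differs from it by a parabolic element, so it lies outside that rotation group $\mathcal K$. The closed semigroup they generate contains $\mathcal K$, $h$, and $h^{-1} \in \mathcal K h \mathcal K$. Since $\mathcal K$ is a maximal subgroup, this semigroup is $PSL_2(\R)$.

Finitely many words therefore approximate all elements of a fixed ball to any given accuracy, for all $\lambda$ in an interval $I_1$ around $\lambda_1$. To obtain (1), write a general element as a product of logarithmically many bounded factors. Approximate them in turn, from the left or from the right, absorbing each error into the next factor.

For (2), choose a tooth whose value $g'$ has a pole $\lambda_0 \in I_1$. The singular value decomposition gives $T_{g'} = k D k'$ with rotations $k, k'$, and $\mu \to \infty$ as $\lambda \to \lambda_0$. The other factors in the map of its link stay bounded, so words of bounded cost cancel them. Enlarge $C_*$, and then take $I_0$ close to $\lambda_0$.
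\end{proof}

A \emph{switch} is a link whose map is written as $M T_t M'$, with $M$ and $M'$ fixed and $t$ variable. We can prescribe the sensitivity of a chain to each of its switches.

\begin{lemma}
\label{l.assembly}
Let $\lambda \in I_0$. Suppose we are given switches $M_k T_{t_k} M_k'$ of costs $s_k$, and gains $1 \geq a_1 \geq \dots \geq a_N \geq e^{-S}$. Using words and attenuators, we can join the switches in order into a chain of cost at most
\begin{equation*}
C S / \beta + C_{\lambda,\kappa} \sum_k ( s_k + \log \| M_k \| + \log \| M_k' \| )
\end{equation*}
whose value $\Phi(t)$ satisfies $\Phi(0) = O(\kappa)$ and $\partial_k \Phi = (1 + O(\kappa)) a_k$ for $\sum |t_k| \leq \kappa$.
\end{lemma}

\begin{proof}
We build the chain from the left. We keep its map at $t=0$ in the form $\alpha u$, with $u \in U$ and $\alpha(x) = z + ax$. Call $z$ the center and $a$ the gain.

Appending an attenuator gives $\alpha u u' D u''$. Write $uu' = \alpha' v$, where $\alpha'$ is affine, $v(x) = x/(1+qx)$, and both are within $O(\kappa)$ of the identity. Then $D^{-1} v D$ is also within $O(\kappa)$ of the identity. So a word of cost $2C_*$ restores the form, with affine part $\alpha \alpha' D$. The gain is multiplied by $e^{-\mu + O(\kappa)}$ and the center moves by $O(\kappa) a$. A word of cost $C_{\lambda,\kappa}$ multiplies the gain by any given factor in $[e^{-2\mu},1]$ and fixes the center. We can thus reach each gain $a_k$ exactly, with at most $2S/\mu$ attenuators in total.

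At gain $a_k$ and center $z_k$, append a word in $U M_k^{-1}$, the $k$th switch, a word in $(M_k')^{-1} U$, and a word restoring the form. The map to the left of $T_{t_k}$, at $t=0$, is $P_k = \alpha_k u_k$ with $u_k = 1 + O(\kappa)$. Moreover,
\begin{equation*}
\Phi(t) = \psi_1 \circ \dots \circ \psi_N(\Phi(0)), \qquad \psi_k = P_k T_{t_k} P_k^{-1}.
\end{equation*}
For $|x - z_k| \leq a_k$ we have $\partial \psi_k / \partial t_k = (1+O(\kappa)) a_k$ and $\psi_k'(x) = 1 + O(|t_k|)$. The moves of the center decay geometrically, so $\Phi(0) = z_k + O(\kappa) a_k$. By downward induction, the argument of $\psi_k$ is also $z_k + O(\kappa) a_k$. Conclude by the chain rule.
\end{proof}

We now cover almost all scales by random translates of the digits, in the manner of an additive complement \cite{Lorentz}, and steer the chain greedily.

\begin{proof}[Proof of \lref{fluctuations}]
Choose $\kappa$ small and $\beta$ large in terms of $K$. Take $I_0$ from \lref{words} and $\lambda \in I_0$ as in \lref{cubes}. Let $L$ be large, fix $Q$, $x$, and $J$, and set
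\begin{equation*}
S = (K + \tfrac1{10}) L, \quad n = \lfloor S^{1/10} \rfloor, \quad \delta = S^{-2}, \quad d_j = \delta \rho^j, \quad \rho = \tfrac12 (1 + C_0 \kappa),
\end{equation*}
with $C_0$ a large absolute constant. We use the indices $0 \leq j \leq j_*$, where $j_*$ is the first with $d_j \leq e^{-S}$. For small $\kappa$ we have $2^{j_*+1} \leq e^{KL + L/4}$.

\emph{Step 1: Covering.} Let $w = n \log^{1/6} n$ and $N = \lceil (S+1)/w \rceil$. Independently for $1 \leq i \leq N$, draw a cube from the mixture in \lref{cubes} and a uniform $\sigma_i \in [(i-1)w, iw]$. A bit of the $i$th cube, of size $\Delta$, \emph{serves} $j$ if $d_j \leq e^{-\sigma_i} \Delta \leq (1+\kappa) d_j$. No bit serves two indices.

Suppose $d_j \leq \frac12 e^{-n^9}$. For any cube, the shifts $\sigma \in [0,Nw]$ for which some bit serves $j$ have measure at least $c \kappa n \log^{1/3} n$. The cubes are identically distributed, so the probabilities that they serve $j$ sum to at least $c \kappa \log^{1/6} n$. The expected number of unserved indices is thus at most
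\begin{equation*}
C n^9 + C S \exp(-c \kappa \log^{1/6} n) = o(S / \log S).
\end{equation*}
With probability at least $1/2$, the cubes admit shifts that leave only $o(S/\log S)$ indices unserved. Fix such cubes and shifts, and designate one serving bit for each served index.

\emph{Step 2: Steering.} The link holding the $i$th cavity is a switch with variable $t - t(0)$. Give it gain $e^{-\sigma_i}$. It contributes $O(n)$ to the sum in \lref{assembly}. For each unserved $j$, the designated bit is a choice between the two basic links. After conjugation by a dilation, this is a switch with variable in $\{0,\delta\}$ that contributes $O(\log S)$. Give it gain $\rho^j$.

The variables sum to $o(1)$, and \lref{assembly} gives a chain of cost at most $CS/\beta + o(S)$. Whatever the other bits are, raising the $j$th designated bit increases $\Phi$ by between $(1 - C_0 \kappa) d_j$ and $(1 + C_0 \kappa) d_j$.

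Let $y \in \Phi(0) + [\delta/2,\delta]$. Set the designated bits to zero and the others arbitrarily. Then $\Phi = \Phi(0) + o(\delta)$, so $0 \leq y - \Phi \leq 2 d_0$. For $j = 0, \dots, j_*$, raise the $j$th designated bit if this keeps $\Phi \leq y$. In either case we then have $0 \leq y - \Phi \leq (1 + C_0 \kappa) d_j = 2 d_{j+1}$. We end with $|\Phi - y| \leq 2 e^{-S}$.

It remains to aim at $J$. For large $\beta$ the chain has length at most $L/10$, and it has height $O(n)$. So, up to reflection, it fits in $Q$ at the end of a path of length $O(n)$ from $x$. A map $h$ with $\|h\| \leq S^C$ sends $\Phi(0) + [\delta/2,\delta]$ onto any prescribed half of the circle of angles. Insert a word in $Uh$ between the path and the chain, with $h$ chosen so that some $y$ in this interval is sent to the midpoint of $J$. The word and the path expand angles by at most $e^{o(L)}$. Steering to $y$ therefore puts the angle at $x$ in $J$.

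\emph{Step 3: Probability.} A \emph{layout} is a list of links in which the $N$ rectangles $\cM$ are left random. Let $s = CS/\beta + o(S)$ bound the cost. By Steps 1 and 2, with probability at least $\frac12 8^{-N} 2^{-j_*-1}$, a sequence of $N$ independent cavities can be placed in some layout so that the angle lies in $J$. There are at most $C^s$ layouts, so one of them succeeds with at least $C^{-s}$ times this probability. It occurs in $Q$, with all other edges touching it closed, with probability at least $c^s$. Thus
\begin{equation*}
\P( \arctan g_{Q,x}(\lambda) \in J ) \geq e^{-KL - L/4 - CS/\beta - o(L)} \geq e^{-L} |J|. \qedhere
\end{equation*}
\end{proof}

\section{Observation by sparse probes}

In this section $\lambda$ is $K$-rich, $L$ is large, and $\ep = e^{-KL}$. We write $a \lesssim b$ for $a \leq e^{CL} b$. It is important that $C$ does not depend on $K$.

A \emph{tile} is a translate of $[0,L)^2$ by $L \Z^2$. It is \emph{sealed} if no open edge leaves it, and a \emph{port} if exactly one does. That edge joins the \emph{root} inside to the \emph{host} outside. Add to the angle $\arctan g_{Q,\mathrm{root}}$ of a port an independent uniform variable in $[0,\ep]$. By \eref{rich}, this \emph{smoothed angle} has a density $\rho_\lambda \geq e^{-L}$. Declare a port with smoothed angle $\vartheta$ a \emph{probe} with probability $e^{-L} / (\pi \rho_\lambda(\vartheta))$. Then a port is a probe with probability $e^{-L}$, and the smoothed angle of a probe is uniform.

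We show that a solution cannot be small at all the probes. Let $X_0 = \Z^2$, let $X_1$ be the union of the sets $Q^+$ over sealed tiles, and let $X_2$ be the union of the probes and their hosts. Put $\tau = \exp(-L^9)$ and
\begin{equation*}
\cQ_{i,U}(u) = \| (A - \lambda) u \|_U^2 + \| u \|_{X_i \cap U^+}^2 + \tau \| u \|_{U^+}^2,
\end{equation*}
where $\| \cdot \|_U$ is the $\ell^2(U)$ norm.

We regard $X_i$ as a random sample of $X_{i-1}$. Fix a union $V$ of tiles and one of the four parity classes of tiles in $V$. No edge touches two tiles of a class. Define candidates, selected candidates, sets $Z_Q$, and a matrix $A_0$ as follows.
\begin{itemize}
\item[$i=1$:] Every tile in the class is a candidate, the sealed ones are selected, and $Z_Q = Q^+$. Obtain $A_0$ from $A$ by resampling the edges touching each selected tile, conditioned on the tile not being sealed.
\item[$i=2$:] Fix also one of the $CL$ positions $e$ of a leaving edge. The candidates are the sealed tiles and the probes with edge $e$. The latter are selected, and $Z_Q$ is $Q$ together with the outer end of $e$. Obtain $A_0$ by sealing each selected tile and resampling its interior.
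\end{itemize}
In both cases $A_0$ determines the candidates. Given $A_0$ and the auxiliary variables of the tiles outside $V$, they are selected independently, with probability at least $e^{-C_1 L}$ for a constant $C_1$. Since $A - A_0$ is supported on the selected sets $Z_Q$,
\begin{equation}
\label{e.compare}
\| (A_0 - \lambda) u \|_U^2 + \sum_{Q \text{ selected}} \| u \|_{Z_Q}^2 \leq C \cQ_{i,U}(u) \quad \mbox{for } U \supseteq V.
\end{equation}

The law of $A_0$ depends on $\lambda$ when $i=2$. We can nevertheless average over the energy.

\begin{lemma}
\label{l.dirichlet}
Fix $C_2$ and let $K$ be large in terms of $C_2$. For almost every $K$-rich $\lambda$ and all large $L$, the following holds whenever $U$ and $V$ are squares or square annuli made of tiles, within distance $e^{C_2 L}$ of the origin. With probability at least $1 - e^{-C_2 L}$, the restrictions of $A - \lambda$ and $A_0 - \lambda$ to $U$ have inverses of norm $\lesssim 1$. The implicit constant depends on $C_2$.
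\end{lemma}

\begin{proof}
There are $\lesssim 1$ choices of $U$, $V$, the class, and $e$. For $A$, and for $A_0$ when $i=1$, use \eref{average}, Markov's inequality, and Borel--Cantelli. In particular, we may assume that every tile in $U$ has $\| (A_Q - \lambda)^{-1} \| \lesssim 1$.

Let $i = 2$, and let $\mathcal G$ be the set of $\lambda$ satisfying \eref{rich} at this $L$. In $A_0|_U$, delete each port of the class in $V$ with edge $e$, and add the tangent of its smoothed angle as a potential at its host. Call the result $H(\lambda)$. Its law depends on $\lambda$ only through these independent angles, which have density $(\rho_\lambda - e^{-L}/\pi)/(1 - e^{-L})$.

We couple these angles monotonically. Lift the smoothed angle of an unconditioned port to a continuous decreasing function $\Theta(\lambda)$, whose variation is at most $\pi L^2$. The function
\begin{equation*}
F_\lambda(x) = (1 - e^{-L})^{-1} \left( \E \lfloor (x - \Theta(\lambda))/\pi \rfloor - e^{-L} x / \pi \right)
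\end{equation*}
is nondecreasing in $\lambda$. For $\lambda \in \mathcal G$, its derivative in $x$ is the required density. Applying $F_\lambda^{-1}$ to a uniform variable in $[0,1]$ thus gives an angle with the right law. It is nonincreasing on $\mathcal G$, with variation at most $CL^2$.

Under this coupling, $\mathcal G$ splits into $\lesssim 1$ pieces on which all the potentials are nonincreasing. On each piece, the eigenvalues of $H(\lambda) - \lambda$ decrease at rate at least one. So $|\{ \lambda \in \mathcal G : \| (H(\lambda) - \lambda)^{-1} \| \geq t \}| \lesssim 1/t$, and the desired bound for $H(\lambda)$ follows as before. The true values of the ports differ from the smoothed ones by $\lesssim \ep$, which is negligible for large $K$. Conclude by the Schur complement formula.
\end{proof}

The next lemma uses the determinant argument of online row sampling \cite{CMP}.

\begin{lemma}
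\label{l.sampling}
Condition on $A_0$ and the auxiliary variables outside $V$. Let $\cQ(u) \geq \tau \| u \|^2$ be a fixed quadratic form on the functions on a set of size $\lesssim 1$ containing $V^+$. Suppose $\| u \|_{V^+}^2 \lesssim \cQ(u)$ on a subspace of codimension at most $D$, where $D \geq 1$. Then, with probability at least $1 - \exp(-c e^L)$, all but $e^{(C_1+1)L} D$ candidates $Q$ satisfy
\begin{equation*}
\| u \|_{Z_Q}^2 \lesssim \cQ(u) + \sum_{Q' \text{ selected}} \| u \|_{Z_{Q'}}^2 \quad \mbox{for all } u.
\end{equation*}
\end{lemma}

\begin{proof}
Go through the candidates in order, adding $T^{-1} \| u \|_{Z_Q}^2$ to the form whenever $Q$ is selected. For a suitable $T \lesssim 1$, the min-max principle shows that the determinant grows in total by a factor of at most $3 (C/\tau)^D$.

Call a candidate \emph{active} if, on its turn, $T^{-1} \| u \|_{Z_Q}^2$ exceeds the current form for some $u$. Inactive candidates satisfy the conclusion. Selecting an active candidate at least doubles the determinant, so this happens at most $CDL^9$ times. On the other hand, each active candidate is selected with conditional probability at least $e^{-C_1 L}$. Conclude by Chernoff's bound.
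\end{proof}

A first round of sampling reduces the codimension, and a second round removes it.

\begin{lemma}
\label{l.observation}
If $K \geq C$, then, for almost every $K$-rich $\lambda$ and all large $L$, there is a multiple $r$ of $L$ with $e^L \leq r \lesssim 1$ such that, with probability at least $1 - e^{-L}$,
\begin{equation}
\label{e.observation}
\| u \|_{B_r}^2 \lesssim \cQ_{2,B_{4r}}(u) \quad \mbox{for all } u.
\end{equation}
\end{lemma}

\begin{proof}
Let $r_0 = L$ and $r_i = r_{i-1}^2 \lceil e^{(2C_1+4)L} \rceil$. We show for $i = 0,1,2$ that $\| u \|_{B_{r_i}}^2 \lesssim \cQ_{i,B_{4r_i}}(u)$, with failure probability $e^{-C_2 L}$ for any prescribed $C_2$. The implicit constants depend on $C_2$ but the radii do not, so we may take union bounds freely. The case $i=0$ is trivial. For $i \geq 1$, write $r = r_{i-1}$ and $R = r_i$, and assume the previous inequality for all translates by $L\Z^2$ in $B_{4R}$.

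First take $V = \mathcal A = B_{4R} \setminus B_{3R}$ and $\cQ(u) = \| (A_0 - \lambda) u \|_{\mathcal A}^2 + \tau \| u \|_{\mathcal A^+}^2$. By \lref{dirichlet}, the hypothesis of \lref{sampling} holds on the functions vanishing on $\mathcal A^+ \setminus \mathcal A$, so $D \leq CR$. Call a tile \emph{bad} if it is an exception in \lref{sampling} for some class and position. There are at most $e^{(C_1+2)L} R$ bad tiles. By \eref{compare}, the part $Z$ of $X_{i-1}$ contributed by any other tile of $\mathcal A$ satisfies $\| u \|_Z^2 \lesssim \cQ_{i,\mathcal A}(u)$.

Some ring $B_{s+10r} \setminus B_{s-10r}$ in $\mathcal A$, with $s \in r\Z$, contains at most $C r e^{(C_1+2)L}$ bad tiles. Suppose $u$ vanishes on $Q^+$ for each of them. The inductive hypothesis along the middle of the ring then gives
\begin{equation}
\label{e.ring}
\| u \|_{B_s^+ \setminus B_s}^2 \lesssim \cQ_{i,\mathcal A}(u).
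\end{equation}

Next take $V = B_{2R}$, with its own matrices $A_0$, and
\begin{equation*}
\cQ(u) = \| (A_0 - \lambda) u \|_{B_{4R}}^2 + \tau \| u \|_{B_{4R}^+}^2 + \cQ_{i,\mathcal A}(u).
\end{equation*}
The last term is fixed by the conditioning, because $\mathcal A$ is far from $V$. By \eref{ring} and \lref{dirichlet} on $B_s$, we may apply \lref{sampling} with $D \leq C L^2 r e^{(C_1+2)L}$. So $B_{2R}$ has at most $C L^3 r e^{(2C_1+3)L} = o(R/r)$ bad tiles, and some ring in $B_{2R} \setminus B_R$ has none. For this ring, \eref{ring} holds for all $u$, with $\cQ_{i,B_{4R}}$ on the right. Conclude by applying \lref{dirichlet} to $A$ inside the ring.
\end{proof}

\section{Conductance upper bound}

Let $H = H_0 - i B B^T$ be invertible, with $H_0$ real symmetric and $B$ real. The columns of $B$ are \emph{channels}. The resolvent identity shows that $S = 1 + 2i B^T H^{-1} B$ is symmetric and unitary. For a real function $f$ on the channels, define
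\begin{equation*}
\cE = \sum_{a,b} |S_{a,b}|^2 (f_a - f_b)^2.
\end{equation*}
To \emph{close} a channel $b$ with value $v \in \R$ is to replace $-i b b^T$ by $v b b^T$. Write $S(v)$ and $\cE(v)$ for the results. The following computation is from \cite{OpenAI}.

\begin{lemma}
\label{l.closing}
Suppose $w = (S_{a,b})_{a \neq b}$ is nonzero, and let $d = \| w \|^{-2} \sum_a |w_a|^2 (f_a - f_b)^2$. If $\vartheta$ is uniform on $\R/\pi\Z$, then
\begin{equation*}
\E \, \cE(\tan \vartheta) \leq \cE \quad \mbox{and} \quad |\cE(v) - \cE(v')| \leq C d \, \| S(v) - S(v') \|.
\end{equation*}
If $\vartheta'$ is a random angle within $\ep$ of $\vartheta$, then $\E \, \cE(\tan \vartheta') \leq \cE + C d \ep$.
\end{lemma}

\begin{proof}
Let $S_1$ be $S$ without row and column $b$. The rank one formula gives
\begin{equation*}
S(v) = S_1 + \zeta w w^T, \qquad \zeta = \frac{z}{1 - S_{b,b} z}, \qquad z = \frac{v+i}{v-i}.
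\end{equation*}
Assume $f_b = 0$ and view $f$ as a diagonal matrix. Using $\cE = 2 \tr f^2 - 2 \tr S^* f S f$, compute
\begin{equation*}
\cE(v) = \cE - 4 \re ( \zeta \, w^T f S_1^* f w ) - 2 |\zeta|^2 (w^* f w)^2.
\end{equation*}
For $v = \tan \vartheta$, the point $z$ is uniform on the unit circle, so $\E \zeta = 0$. This gives the first bound. The second follows from $|w^T f S_1^* f w| \leq d \|w\|^2$, $(w^* f w)^2 \leq d \| w \|^4$, and $|\zeta| \| w \|^2 \leq 2$. Finally, $\| w \|^2 \zeta$ travels once around a circle of radius one. So the mean length it covers on $[\vartheta - \ep, \vartheta + \ep]$ is $4 \ep$.
\end{proof}

We now interpolate between an absorbing operator and $A$. Fix a large integer $M$ depending on $p$ and $W$, and then a large $K$. Let $\lambda$ be $K$-rich and satisfy Lemmas \ref{l.typical} and \ref{l.observation}. Define ports and probes of \emph{generation} $j$ using tiles of side $L_j = M^j$, and let $\ep_j = e^{-K L_j}$. We use only $j \geq j_0$, where $j_0$ is large depending on $\lambda$.

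Let $f$ be supported in $B_{N/4}$ and let $\Lambda = B_N$, with $N$ large. For almost every $\lambda$, almost surely, $G|_\Lambda = (A_\Lambda - \lambda - \Sigma)^{-1}$. Here $\Sigma$ is the boundary value of the Schur complement term from outside $\Lambda$. It is symmetric, it is supported on the boundary layer of $\Lambda$, and $\im \Sigma \geq 0$. Factor $\im \Sigma$ into \emph{boundary channels}, which we regard as located at a corner of $\Lambda$.

A \emph{cell} is a port $Q$ that is maximal among the ports with $Q^+ \subseteq \Lambda$ and $0 \notin Q$. Since tiles are nested, the event that the cells form a given family does not depend on the edges inside its members. So, given the cells and all other edges, their interiors and auxiliary variables are independent and have their original laws. If the host of a cell lies in another cell, then the two are cut off from everything else, and we ignore both. Let $\Omega$ be $\Lambda$ with all the cells removed.

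Define $H_j$ on $\ell^2(\Omega)$ by starting with $A_\Omega - \lambda - \Sigma$ and adding
\begin{itemize}
\item a source channel $\delta_0$,
\item an absorbing channel $\ep_j^{1/2} \delta_x$ at each $x \in \Omega$,
\item a channel $\delta_{\mathrm{host}}$ for each cell that is a probe of generation at least $j$, and
\item the potential $g_{Q,\mathrm{root}}$ at the host of every other cell.
\end{itemize}
Let $\cE_j$ be its energy, where each channel takes the value of $f$ at its location.

We pass from $H_j$ to $H_{j+1}$ one channel at a time, in a fixed order. Close each probe of generation $j$ with its true value. Split each absorbing channel into two of squared norms $\ep_{j+1}$ and $\ep_j - \ep_{j+1}$, which does not change the energy, and close the second with value zero. Call the operators along the way \emph{states}. Below, $\lesssim$ refers to $L = L_{j+1}$.

Given a state $H$ and $x \in \Omega$, let $u = H^{-1} \delta_x$. Let $a(y)$ be the sum of $|b^T u|^2$ over the channels $b$ at $y$. Then $\sum_y a(y) = \im u_x$. Extend $u$ into each cell that acts as a potential by solving $(A - \lambda) u = 0$ there, and into the other cells by zero. Then
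\begin{equation}
\label{e.residual}
(A_\Lambda - \lambda - \Sigma) u = \delta_x + \sum_{y \in \Omega} h_y, \qquad \operatorname{supp} h_y \subseteq \{ y \}^+, \qquad \| h_y \|^2 \leq C a(y).
\end{equation}
The probes of generation $j+1$ absorb this wave close to $x$.

\begin{lemma}
\label{l.range}
There are random variables $0 \leq q_{x,y} \leq 1$ such that $a(y) \leq q_{x,y} \sum_{y'} a(y')$ in every state. This remains true if the next channel to be closed is at $x$ and is omitted from $a$. Moreover,
\begin{equation*}
\E q_{x,y} \lesssim (1 + |x-y|)^{-100} \quad \mbox{if $x$ or $y$ lies in } B_{N/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Take $r$ from \lref{observation}. Call $z \in r\Z^2$ \emph{good} if the translate of \eref{observation} by $z$ holds and $z + B_{5r}$ meets no port of generation above $j+1$. Call $z$ \emph{usable} if also $z + B_{5r} \subseteq \Lambda \setminus \{0,x\}$.

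Near a usable $z$, every probe of generation $j+1$ is a cell, and every cell has side at most $L$. Bound the first term of the form in \eref{observation} by \eref{residual}, and the second by the probe channels. For the third, use $a(y) \geq \ep_{j+1} |u_y|^2$ on $\Omega$ and the bound $\| (A_Q - \lambda)^{-1} \| \leq \exp(L^8)$ from \lref{typical}. This gives
\begin{equation}
\label{e.usable}
\| u \|_{z+B_r}^2 \lesssim \sum_{y \in z + B_{5r}} a(y).
\end{equation}

We apply a Combes--Thomas argument. Give an edge, open or not, length one if it touches $z + B_{r/2}$ for a usable $z$, and length zero otherwise. Let $\chi$ be the resulting distance from $x$, and let $\varphi = e^{\theta \chi}$ with $\theta \leq 1/r$. The weight $\varphi$ is constant on the boundary layer, so the imaginary part of $\langle \varphi u, H u \rangle = \bar u_x$ gives
\begin{equation}
\label{e.current}
\sum_y \varphi_y a(y) \leq \sum_y a(y) + \sum_{y,y' \in \Omega} A_{y,y'} |\varphi_y - \varphi_{y'}| |u_y| |u_{y'}|.
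\end{equation}
A channel at $x$ contributes equally to the first two sums and may be omitted. By \eref{usable}, the last sum is $\lesssim \theta \sum \varphi_y a(y)$. Choosing $\theta = e^{-CL}$, we obtain $a(y) \leq 2 e^{-\theta \chi(y)} \sum a$.

Let $s = |x-y|/100$, and assume $s \geq Cr$ and that $x$ or $y$ lies in $B_{N/2}$. Any path from $x$ to $y$ crosses the square of radius $s$ about that point, and this square lies in $B_{3N/4}$. A tile of side $L'$ is a port with probability at most $e^{-cL'}$. So a port of side above $r$ comes within $10r$ of the square with probability at most $C s^2 e^{-cr}$.

If we disregard such ports, goodness is finitely dependent on $r\Z^2$. For large $M$ it fails with probability at most $2e^{-L}$. Count self-avoiding chains of boxes from the center of the square. With probability $1 - e^{-cs/r}$, at least half of the first $cs/r$ boxes in every chain are good. At most $C$ of these are unusable, so $\chi(y) \geq cs/r$. Therefore
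\begin{equation*}
\E e^{-\theta \chi(y)} \leq C e^{-c \theta s / r} + C s^2 e^{-cr}.
\end{equation*}
Since $r \geq e^L$, this is $\lesssim s^{-100}$ when $s \leq \ep_{j+1}^{-2}$.

For larger $s$, give length one to every edge not contained in the boundary layer, and take $\theta = c \ep_{j+1}$. Now $a(y) \geq \ep_{j+1} |u_y|^2$ controls the last sum in \eref{current}. We obtain the deterministic bound $a(y) \leq 2 e^{-c \sqrt s} \sum a$.
\end{proof}

Summing the errors over all generations finishes the argument.

\begin{proof}[Proof of \lref{ohm}]
For a channel at $x$, the number $d$ in \lref{closing} is at most
\begin{equation*}
d_x = \sum_y q_{x,y} (f(x) - f(y))^2.
\end{equation*}
By \lref{range} and the triangle inequality along lattice paths, $\sum_x \E d_x \lesssim \| \nabla f \|^2$.

Consider the closure of a probe. Condition on the edges outside the cell interiors, on which cells are probes, and on the interiors of the cells that already act as potentials. This determines the current state and leaves the smoothed angle of our probe uniform. By \lref{closing}, closing all the probes of generation $j$ increases the expected energy by $\lesssim \ep_j \| \nabla f \|^2$.

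Consider the closure of an absorbing channel at $x$, and let $u = H^{-1} \delta_x$ in the state after the closure. The rank one formula and $\sum a = \im u_x$ give $\| S(v) - S(0) \| \leq C \min(1, \ep_j |v| |u_x|)$. Average this over Cauchy $v$ and use \lref{closing}. The energy increases by at most $C d_x (\ep_j |u_x|)^{1/16}$.

To bound $u_x$, apply $G$ to \eref{residual} and use $a(y) \leq q_{x,y} |u_x|$. This gives
\begin{equation*}
|u_x|^{1/2} \leq |G_{x,x}|^{1/2} + C \sum_{y} q_{x,y}^{1/2} \sum_{|y'-y| \leq W} |G_{x,y'}|.
\end{equation*}
Take fourth roots and apply Cauchy--Schwarz, \eref{moment}, and \lref{range}. We get $\E |u_x|^{1/8} \lesssim 1$ for $x \in B_{N/2}$ and $\E |u_x|^{1/8} \lesssim N^4$ for all $x$. If $x \notin B_{N/2}$ and $f(x) \neq f(y)$, then $|x-y| \geq N/4$. So whenever $f(x) \neq f(y)$,
\begin{equation*}
\E \, q_{x,y} |u_x|^{1/16} \lesssim (1 + |x-y|)^{-48}.
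\end{equation*}
Combining the two kinds of closure,
\begin{equation*}
\E \cE_{j+1} \leq \E \cE_j + e^{(CM - K/16) L_j} \| \nabla f \|^2.
\end{equation*}
For large $K$ these errors are summable.

At the first stage, $\| B^T H^{-1} B \| \leq 1$ and $BB^T \geq \ep_{j_0}$ imply $\| H^{-1} B \|^2 \leq \ep_{j_0}^{-1}$. In terms of the Frobenius norm,
\begin{equation*}
\cE_{j_0} = 4 \| B^T H^{-1} [A_\Omega, f] H^{-1} B \|_F^2 \leq C \ep_{j_0}^{-2} \| \nabla f \|^2.
\end{equation*}
Hence $\E \cE_j \leq C_\lambda \| \nabla f \|^2$ for all $j$.

Let $j \to \infty$ with $N$ fixed. Eventually no probes remain, and $H_j$ converges to the Schur complement of $A_\Lambda - \lambda - \Sigma - i \delta_0 \delta_0^T$ onto $\Omega$. This limit is invertible. Its only channels are the source and the boundary channels, and the source has reflection amplitude $(1 + iG_{0,0})/(1 - iG_{0,0})$. By unitarity,
\begin{equation*}
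\liminf_{j \to \infty} \cE_j \geq 8 f(0)^2 \frac{\im G_{0,0}}{|1 - i G_{0,0}|^2}.
\end{equation*}
Fatou's lemma yields \eref{ohm}.
\end{proof}

\end{document}
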